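\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tH}{\widetilde{H}}
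\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Instability and symmetry breaking for the stochastic Navier--Stokes equations with finitely many forced modes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional Navier--Stokes equations with white-in-time noise on finitely many Fourier modes. If these generate a proper sublattice of $\ZZ^2$, the flows with the periodicity of the noise form an infinite-dimensional invariant subspace. We prove that if the Lyapunov exponents transverse to this subspace are negative, the invariant measure is unique. If they are positive, the logarithm of the distance to the subspace has moments of all orders, uniformly in time, and a second invariant measure exists. We verify positivity on an open set of parameters. This gives the first examples of the non-uniqueness predicted by Hairer and Mattingly for sublattice forcing. The proof requires a Lyapunov functional and a Furstenberg--Khasminskii formula for the projective process under degenerate noise. We obtain them by combining a Carleman estimate with holomorphic dependence on the noise.
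\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this article is the long-time behaviour of the vorticity equation
\begin{equation}\label{e:main}
\ud\omega=\big(\nu\Delta\omega-B(\omega,\omega)\big)\ud t+\ud W_t\;,\qquad B(f,g)=\mK f\cdot\nabla g\;,\qquad \mK=\nabla^\perp\Delta^{-1}\;,
\end{equation}
on the torus $\TT^2$. The Wiener process $W$ acts on a finite set $\mZ$ of Fourier modes, which contains two non-collinear vectors of different lengths. Let $\Gamma\subseteq\ZZ^2$ be the lattice generated by $\mZ$. The space $H_\Gamma$ of vorticities with frequencies in $\Gamma$ is invariant, and Hairer and Mattingly \cite{HM} proved that it carries exactly one invariant probability measure $\mu$. If $\Gamma\neq\ZZ^2$, the noise has a smaller period than the torus, and one may ask whether the fluid breaks this symmetry in the long run. It is predicted in \cite[Remark 2.4]{HM} that $H_\Gamma$ becomes linearly unstable at small viscosity, and that this instability creates further invariant measures.

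Our aim is to pass from linear instability to non-uniqueness. Along a solution in $H_\Gamma$, the linearised equation
\begin{equation}\label{e:lin}
\partial_tv=\nu\Delta v-\tB(\omega,v)\;,\qquad \tB(f,g)=B(f,g)+B(g,f)\;,
\end{equation}
preserves the frequencies in each coset $\alpha\in\ZZ^2/\Gamma$, and has a top Lyapunov exponent $\lambda_\alpha$ there. Theorem~\ref{thm:main} shows that if $\lambda_\alpha>0$ for all $\alpha\ne\Gamma$, then every solution started from a smooth $\omega_0\notin H_\Gamma$ satisfies
\begin{equation}\label{e:logmom}
\sup_{t\ge0}\EE\big|\log\dist(\omega_t,H_\Gamma)\big|^p<\infty\;,\qquad\forall p\ge1\;.
\end{equation}
In particular $\mu$ is not the only invariant measure. If instead these exponents are all negative, then it is.

A concrete case to keep in mind is
\[
\mZ=\{\pm(1,1),\pm(1,-1),\pm(2,0)\}\;.
\]
Here $H_\Gamma$ consists of the functions invariant under translation by $(\pi,\pi)$, and the dynamics on $H_\Gamma$ is itself a hypoelliptic Navier--Stokes system. There is one transverse exponent $\lambda$. For any viscosity and any amplitudes with $\lambda\ne0$, we prove that the invariant measure is unique if and only if $\lambda<0$. We also prove that $\lambda>0$ on a non-empty open set of parameters.

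The analogous question for scalar reaction-diffusion equations near zero was answered by Blessing and Rosati \cite{BR}, who single out the Navier--Stokes equations with degenerate noise as an open problem. Their argument uses the maximum principle to control the projective process $\pi_t=v_t/\|v_t\|$. Without it there are two obstructions. The direction $\pi_t$ could escape to high frequencies, where dissipation is arbitrarily strong. It could also have a stationary law whose growth rate is smaller than the top exponent. In either case a solution that leaves a neighbourhood of $H_\Gamma$ might come back along a stable direction.

Our main contribution is to exclude the first scenario with finitely many forced modes. Suppose that $v$ has frequency $N\gg1$. Two short, strong shears move part of its mass to frequencies below $(1-c)N$, but the noise is extremely unlikely to produce them. We therefore multiply the shears by a complex parameter $z$. A Carleman estimate provides a solution of the adjoint equation that detects low frequencies and is holomorphic in $z$. Pairing it with $v$ gives a holomorphic function of size at most $e^{CN}$, which is of order one at $z=1$. Such a function is rarely smaller than $e^{-N^{5/4}}$, even at the tiny Gaussian values of $z$ that the noise does produce. This loss is negligible against the dissipation over a time $N^{-1/2}$, and so the frequency drops with high probability.

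For the second scenario, we show that the support of any stationary law of $(\omega,\pi)$ is a product set whose directions span a dense subspace. It must then contain a direction of maximal growth. A coupling of the trajectories of $\omega$ alone transfers this growth to nearby points. No Malliavin calculus for $\pi$ is required.

\subsubsection*{Literature}
In finite dimensions, transitions to non-uniqueness were established by Coti Zelati and Hairer \cite{CZH} for the Lorenz system, and by Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} for Lorenz 96. Hairer and Stacy \cite{HS} treat Galerkin truncations of \eqref{e:main} forced at a single wavelength. They point out that their method does not immediately apply to sublattice forcing, where the dynamics on the invariant subspace is nonlinear. Our passage from linear to nonlinear instability follows the idea of average Lyapunov functions in stochastic persistence \cite{Ben}. F\"oldes and Stacy \cite{FS} extended this theory to SPDEs, under hypotheses that require tightness of the projective process.

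Without order preservation, such tightness was obtained by Hairer and Rosati \cite{HR} and, for Navier--Stokes, by Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY}. Lian, Liu and Lu \cite{LLL} and Punshon-Smith and Rosati \cite{PR} then proved unique ergodicity of the projective process and the Furstenberg--Khasminskii formula. These results on Navier--Stokes assume that all modes are forced, and \cite{PR} notes that the Lyapunov structure is not known otherwise. For scalars transported by finitely many white-in-time modes see \cite{Sta}. Rowan \cite{Row} shows that escape to high frequencies does occur for suitable deterministic velocity fields.

Several of our tools are classical: Dirichlet quotients and convex weights in time \cite{AN}, analytic norms \cite{FT}, saturation \cite{AS}, the link between irreducibility and uniqueness of the exponent \cite{FK}, and the stability of exponents under exponentially decaying perturbations \cite{Rue}. Analyticity in Cameron--Martin directions is used in \cite{PR}, for a different and qualitative purpose.

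\subsection*{Structure of the paper}
Section~\ref{sec:main} contains the statements. Section~\ref{sec:lyap} treats the linearised problem, and Section~\ref{sec:nonlin} the nonlinear one. Both rest on two propositions whose proofs come last: the Furstenberg--Khasminskii formula in Section~\ref{sec:proj}, and the drop in frequency in Section~\ref{sec:lower}.

\subsection*{Notation}
The torus $\TT^2=\RR^2/2\pi\ZZ^2$ carries the normalised Lebesgue measure. Functions have mean zero and are written $f=\sum_{k\ne0}f_ke_k$, with $e_k(x)=e^{ik\cdot x}$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and Hermitian product of $L^2$, and
\[
\|f\|_s^2=\sum_k|k|^{2s}|f_k|^2\;,\qquad |f|_r^2=\langle f,f\rangle_r=\sum_ke^{2r|k|}|f_k|^2\;,\qquad s,r\in\RR\;.
\]
For $S\subseteq\ZZ^2$, let $L_S$ be the complex subspace of $L^2$ with frequencies in $S$, and $P_S$ the projection onto it. If $S=-S$, then $H_S$ denotes the real-valued functions in $L_S$, and $H=H_{\ZZ^2}$. With $j^\perp=(-j_2,j_1)$ we have
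\begin{equation}\label{e:coef}
\tB(e_j,e_k)=c(j,k)e_{j+k}\;,\qquad c(j,k)=(j^\perp\cdot k)\big(|j|^{-2}-|k|^{-2}\big)\;.
\end{equation}
Invariant and stationary measures are probability measures. The constant $C$ may change from line to line.

\section{Setting and main results}\label{sec:main}

\begin{assumption}\label{a:noise}~
\begin{enumerate}
\item \textbf{(Modes)} The set $\mZ\subset\ZZ^2\setminus\{0\}$ is finite and symmetric, and contains two non-collinear vectors of different lengths. We write $\Gamma$ for the group it generates.
\item \textbf{(Noise)} $W_t=\sum_{k\in\mZ}q_k\phi_k\beta^k_t$, with $q_k>0$ and independent Brownian motions $\beta^k$. For each pair $\pm k$, one of $\phi_k,\phi_{-k}$ is $\cos(k\cdot x)$ and the other is $\sin(k\cdot x)$.
\end{enumerate}
\end{assumption}

By \cite[Theorems 2.1 and 2.3]{HM}, there is a unique invariant measure $\mu$ on $H_\Gamma$. For $\omega_0\in H_\Gamma$ and a coset $\alpha\in\ZZ^2/\Gamma$, let $\Phi_{s,t}$ be the solution operator of \eqref{e:lin} on $L_\alpha$. If $\omega_0$ has law $\mu$, the subadditive ergodic theorem yields a deterministic limit
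\[
\lambda_\alpha=\lim_{t\to\infty}\frac1t\log\|\Phi_{0,t}\|=\lim_{t\to\infty}\frac1t\,\EE\log\|\Phi_{0,t}\|\in[-\infty,\infty)\;.
\]
Complex conjugation shows that $\lambda_{-\alpha}=\lambda_\alpha$. Our first result includes the case $\alpha=\Gamma=\ZZ^2$, where $\lambda_\alpha$ is the usual top Lyapunov exponent of the hypoelliptic Navier--Stokes equations.

\begin{theorem}\label{thm:linear}
Under Assumption~\ref{a:noise}, each $\lambda_\alpha$ is finite and continuous in $(\nu,q)$. For every $\omega_0\in H_\Gamma$ and every $v_0\in L_\alpha\setminus\{0\}$,
\[
\lim_{t\to\infty}t^{-1}\log\|v_t\|=\lambda_\alpha\qquad\text{almost surely.}
\]
The process $(\omega_t,v_t/\|v_t\|)$ in $H_\Gamma\times L_\alpha$ has a stationary measure, and every such measure $\fm$ satisfies
\[
\lambda_\alpha=-\int\big(\nu\|\pi\|_1^2+\Re\langle B(\pi,\omega),\pi\rangle\big)\,\fm(\ud\omega,\ud\pi)\;.
\]
\end{theorem}

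The main result concerns the nonlinear equation. It holds at every viscosity.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{a:noise} hold with $\Gamma\ne\ZZ^2$.
\begin{enumerate}
\item If $\lambda_\alpha<0$ for all $\alpha\neq\Gamma$, then $\mu$ is the only invariant measure of \eqref{e:main} on $H$.
\item Let $\Gamma\subsetneq\Gamma'\subseteq\ZZ^2$ be a lattice such that $\lambda_\alpha>0$ for all $\alpha\subseteq\Gamma'\setminus\Gamma$. Then \eqref{e:logmom} holds for every $\omega_0\in H_{\Gamma'}\setminus H_\Gamma$ with $\|\omega_0\|_1<\infty$. Moreover, there is an invariant measure $\mu'$ under which $\log\dist(\omega,H_\Gamma)$ has moments of all orders. In particular $\mu'(H_\Gamma)=0$.
\item If $\lambda_\alpha>0$ for one coset $\alpha$ of order $2$, $3$ or $4$, then \eqref{e:main} has more than one invariant measure.
\end{enumerate}
\end{theorem}

Suppose that $m\ZZ^2\subseteq\Gamma$ for some $m\in\{2,3,4\}$, as happens for every proper sublattice of index at most four. Then the sign of $\max_{\alpha\ne\Gamma}\lambda_\alpha$ decides uniqueness whenever this number is not zero. Uniqueness is known at large viscosity \cite{Mat}. The next result shows that the other alternative occurs.

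\begin{theorem}\label{thm:example}
Let $j\in\ZZ^2\setminus\{0\}$ with $j_1+j_2$ even, and let $\Gamma$ be generated by $\mZ_*=\{\pm j,\pm j^\perp\}$. Let $\mZ$ be any finite symmetric set with $\mZ_*\subsetneq\mZ\subset\Gamma\setminus\{0\}$, and fix $q_k>0$ for $k\in\mZ_*$. For every sufficiently small $\nu$ there is a $\delta(\nu)>0$ with the following property. If $0<q_k<\delta(\nu)$ for all $k\in\mZ\setminus\mZ_*$, then the coset $\alpha=\frac12(j+j^\perp)+\Gamma$, which has order two, satisfies $\lambda_\alpha>0$. Hence \eqref{e:main} has several invariant measures for a non-empty open set of parameters $(\nu,q)$.
\end{theorem}

\begin{remark}
We do not prove the full prediction of \cite{HM}, since $\delta$ depends on $\nu$. Theorem~\ref{thm:main} leaves open the critical case, and exponents of mixed signs on cosets of order five or more. The bound \eqref{e:logmom} is weaker than the negative moments available for scalar equations \cite{BR}. Finally, we neither need nor prove uniqueness of $\fm$.
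\end{remark}

The substitution $\omega_t=\nu\omega'_{\nu t}$ replaces $(\nu,q)$ by $(1,\nu^{-3/2}q)$ and divides the exponents by $\nu$. \emph{From now on $\nu=1$.}

For Theorem~\ref{thm:example} we need one limiting case outside Assumption~\ref{a:noise}, which we call the \emph{shell case}: $\mZ=\{(\pm1,\pm1)\}$ and $\alpha=\{k: k_1+k_2\text{ odd}\}$. Set $\mR=1+2\Delta^{-1}$. The form $\langle\mR\omega,\omega\rangle$ is a combination of enstrophy and energy that does not involve the forced modes, so only the viscosity changes it. On $H_\Gamma$ it is comparable to $\dist(\omega,H_\mZ)^2$ and decays exponentially, as in Marchioro's argument \cite{Mar}. On $H_\mZ$ the nonlinearity vanishes. So $H_\Gamma$ again carries a unique invariant measure $\mu$, now a Gaussian on $H_\mZ$, and $\lambda_\alpha$ is defined as before.

\section{The Lyapunov functional for the linearised problem}\label{sec:lyap}

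It is convenient to study an equation slightly more general than \eqref{e:lin}. Fix a lattice $\Gamma\subseteq\Gamma_1\subseteq\ZZ^2$ and a union $S$ of cosets of $\Gamma$. For a solution $\omega$ of \eqref{e:main} in $H$, consider
\begin{equation}\label{e:gen}
\partial_tv=\Delta v-P_S\tB(M\omega,v)\;,\qquad v_0\in L_S\setminus\{0\}\;,\qquad M=\tfrac12(1+P_{\Gamma_1})\;.
\end{equation}
If $\omega_0\in H_\Gamma$, this is \eqref{e:lin}. If instead $\omega_0\in H_{\Gamma_2}$ for a lattice $\Gamma_2\supsetneq\Gamma_1$, and $S=\Gamma_2\setminus\Gamma_1$, then expanding $B(\omega,\omega)$ shows that
\begin{equation}\label{e:exact}
v=P_S\omega\ \text{ solves \eqref{e:gen}}\;,\qquad \|v\|=\dist(\omega,H_{\Gamma_1})\;.
\end{equation}

Both equations can be solved pathwise for every continuous $H_\mZ$-valued path $W$. Solutions are smooth in space at positive times. They depend continuously on $(\omega_0,v_0,W)$ in $C_tL^2\cap L^2_tH^1$, locally in time. We use these standard facts freely, and write
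\[
\pi_t=v_t/\|v_t\|\;,\qquad \Lambda_t=\|\pi_t\|_1^2\ge1\;,\qquad F(\omega,\pi)=-\|\pi\|_1^2-\Re\langle B(\pi,M\omega),\pi\rangle\;.
\]

\subsection{Control of the frequency}

In this subsection and in Section~\ref{sec:lower} we only assume that $q_{\pm j},q_{\pm j'}>0$ for two non-collinear $j,j'\in\mZ$. The other amplitudes may vanish, and all estimates are locally uniform over such $q$.

\begin{lemma}\label{lem:apriori}
There are $\eta_0,c_0>0$ such that for $\eta\in(0,\eta_0]$ and $t\in[0,1]$,
\begin{equation}\label{e:exp}
\EE\exp\Big(\eta\|\omega_t\|^2+c_0\eta\int_0^t\|\omega_s\|_1^2\ud s\Big)\le C\exp\big(\eta e^{-t}\|\omega_0\|^2\big)\;.
\end{equation}
Furthermore, $\frac{\ud}{\ud t}\log\|v_t\|=F(\omega_t,\pi_t)$, and for every $\ve>0$,
\begin{gather}
|F|\le C(1+\|\omega\|)\Lambda\;,\qquad F\le-\Lambda/2+C\|\omega\|_1^{4/3}\;,\label{e:F}\\
\dot\Lambda+\|(\Delta+\Lambda)\pi\|^2\le C\|\omega\|_1^2\Lambda\;,\label{e:L1}\\
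\dot\Lambda\le(\ve\|\omega\|_1^2+C_\ve)(\Lambda+C_\ve)\;.\label{e:L2}
\end{gather}
\end{lemma}

\begin{proof}
It\^o's formula gives $\|\omega_t\|^2+\int_0^te^{s-t}\|\omega_s\|_1^2\ud s\le e^{-t}\|\omega_0\|^2+C+\mM$, where $\mM$ is a stochastic integral with quadratic variation at most $C\int_0^te^{s-t}\|\omega_s\|^2\ud s$. The exponential supermartingale yields \eqref{e:exp} with $c_0=1/(2e)$.

Next, $\|\mK\pi\|_{L^\infty}\le C\|\pi\|_{1/2}\le C\Lambda^{1/4}$. This gives \eqref{e:F}, after an integration by parts for the first bound. A direct computation shows that
\[
\tfrac12\dot\Lambda=-\|(\Delta+\Lambda)\pi\|^2+\Re\langle\tB(M\omega,\pi),(\Delta+\Lambda)\pi\rangle\;.
\]
Since $\|\tB(M\omega,\pi)\|^2\le C\|\omega\|_1^2\Lambda$, we obtain \eqref{e:L1}. For \eqref{e:L2}, split $\mK M\omega=u^<+u^>$ at frequency $m$. After integration by parts, the transport by $u^<$ contributes at most $\|\nabla u^<\|_{L^\infty}\Lambda\le C_m\|\omega\|\Lambda$. Also $\|u^>\|_{L^\infty}\le Cm^{-1}\|\omega\|_1$. By Young's inequality,
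\[
\dot\Lambda\le C_m\|\omega\|\Lambda+C\|\omega\|_1^2\big(m^{-2}\Lambda+\Lambda^{1/2}\big)\;,
\]
and it remains to take $m$ large.
\end{proof}

In particular $v_t$ never vanishes, and $(\omega_t,\pi_t)$ is a Feller process for the $L^2$ topology. The lemma only limits the growth of $\Lambda$. The restoring mechanism is the following statement, proved in Section~\ref{sec:lower}.

\begin{proposition}\label{prop:drop}
For all $R,\ve>0$ there is an $L$ such that $\PP(\Lambda_1>\ve\Lambda_0)\le\ve$ whenever $\|\omega_0\|\le R$ and $L\le\Lambda_0<\infty$.
\end{proposition}

For a small $\eta>0$ define
\[
V=e^{\eta\|\omega\|^2}\Lambda^2\;,\qquad \mE=\|\omega\|_1^2+\|\pi\|_2+F^2\;.
\]
By \eqref{e:F} we have $F^2\le CV$.

\begin{proposition}\label{prop:V}
If $r\ge1$ and $2r\eta\le\eta_0$, then for all $t\ge0$,
\begin{equation}\label{e:V}
\EE V_t^r\le C(2^{-t}V_0^r+1)\;,\qquad \int_0^t\EE\,\mE_s\ud s\le C(V_0+t)\;.
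\end{equation}
\end{proposition}

\begin{proof}
Combining \eqref{e:exp} with \eqref{e:L2} for $\ve=c_0\eta/2$, we find
\[
(\EE V_t^{2r})^{1/2}\le C\exp\big(r\eta e^{-t}\|\omega_0\|^2\big)\Lambda_0^{2r}\;,\qquad t\le1\;.
\]
Hence $\EE V_1^r\le V_0^r/2$ if $\|\omega_0\|$ exceeds some $R$. Suppose that $\|\omega_0\|\le R$ and $\Lambda_0\ge L(R,\ve)$. Splitting according to the event in Proposition~\ref{prop:drop} and using Cauchy--Schwarz gives $\EE V_1^r\le C_R\ve^{1/2}V_0^r$, which is at most $V_0^r/2$ for small $\ve$. In the remaining region $\EE V_1^r$ is bounded. Iterating proves the first estimate.

The second follows from the first for the term $F^2$, and from the enstrophy balance for $\|\omega\|_1^2$. Finally, $\|\pi\|_2^2=\|(\Delta+\Lambda)\pi\|^2+\Lambda^2$, so \eqref{e:L1} gives
\[
\|\pi\|_2\le\|\pi\|_2^2/\Lambda\le\Lambda+C\|\omega\|_1^2-\tfrac{\ud}{\ud t}\log\Lambda\;.\qedhere
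\]
\end{proof}

\begin{remark}\label{rem:compact}
The sublevel sets of $\mE$ are relatively compact in $L^2\times H^1$, where $F$ is continuous. Thus, if $\int\mE\ud\fm_n$ is bounded, a subsequence of $\fm_n$ converges weakly, together with the integrals of $F$. By \eqref{e:V} this applies to time averages of the law of $(\omega,\pi)$, whose limits are stationary. It also applies to stationary measures: $V$ is almost surely finite under any of them, so \eqref{e:V} gives $\int(V+\mE)\ud\fm\le C$.
\end{remark}

\subsection{An approximate corrector}

In \cite{BR} the fluctuations of the growth rate are removed by solving a Poisson equation. Here a multiple of $V$ serves as a sub- and supersolution. Let $\lambda_-$ and $\lambda_+$ be the infimum and supremum of $\int F\ud\fm$ over the stationary measures of $(\omega,\pi)$ with $\omega\in H_{\Gamma_1}$. They are finite by Remark~\ref{rem:compact}.

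\begin{lemma}\label{lem:corr}
Let $2\eta\le\eta_0$. There is an $A>0$, and for every $\ve>0$ there are $T,\delta>0$, such that the following holds. If $V_0<\infty$, and either $\dist(\omega_0,H_{\Gamma_1})\le\delta$ or $V_0\ge1/\delta$, then $X^\pm_t=\log\|v_t\|\pm AV_t$ satisfy
\[
\EE X^-_T-X^-_0\ge(\lambda_--\ve)T\;,\qquad \EE X^+_T-X^+_0\le(\lambda_++\ve)T\;.
\]
\end{lemma}

\begin{proof}
By \eqref{e:V} there is a $C_1$ such that $\EE\int_0^T|F|\ud t\le C_1(V_0+T)$ and $\EE V_T\le V_0/2+C_1$ for all large $T$. Put $A=4C_1$. Then
\[
\pm(\EE X_T^\pm-X_0^\pm)\le C_1(T+A-V_0)\;.
\]
So both claims hold when $V_0\ge KT$, for a large $K$ independent of $T$. Take $\delta=e^{-T^2}$. For large $T$, it remains to treat initial data with $V_0\le KT$ and $\dist(\omega_0,H_{\Gamma_1})\le\delta$. Since $A(\EE V_T-V_0)\le AC_1$, it suffices to show that for all such data
\[
\frac1T\,\EE\int_0^TF\ud t\in[\lambda_--\ve/2,\lambda_++\ve/2]\;.
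\]
Suppose this fails along a sequence of initial data with $T\to\infty$. By \eqref{e:V} and Remark~\ref{rem:compact}, the laws averaged over $[0,T]$ have a stationary limit $\fm$ with $\int F\ud\fm\notin[\lambda_-,\lambda_+]$. On the other hand, \eqref{e:F} and \eqref{e:exact} with $\Gamma_2=\ZZ^2$ give
\[
\sup_{t\le T}\dist(\omega_t,H_{\Gamma_1})\le\exp\Big(-T^2+C\int_0^T\|\omega_t\|_1^{4/3}\ud t\Big)\;.
\]
The integral has mean $O(T)$, so the right-hand side tends to zero in probability. Hence $\omega\in H_{\Gamma_1}$ under $\fm$, a contradiction.
\end{proof}

The other input, proved in Section~\ref{sec:proj}, identifies $\lambda_\pm$.

\begin{proposition}\label{prop:FK}
Under Assumption~\ref{a:noise}, or in the shell case, let $S=\alpha$. Then every stationary measure $\fm$ of $(\omega,\pi)$ with $\omega\in H_\Gamma$ satisfies $\int F\ud\fm=\lambda_\alpha$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
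Stationary measures exist by Remark~\ref{rem:compact}. Proposition~\ref{prop:FK} gives the formula for $\lambda_\alpha$, and hence its finiteness.

For the almost sure limit we may assume $v_0\in H^1$, by the Markov property at time one. Apply Lemma~\ref{lem:corr} with $\Gamma_1=\Gamma$, $S=\alpha$ and $4\eta\le\eta_0$. Its hypothesis holds at all times, and $\lambda_\pm=\lambda_\alpha$. By \eqref{e:V} the increments of $X^\pm_{nT}$ are bounded in $L^2(\PP)$. Since $X^-\le\log\|v\|\le X^+$, the strong law for martingales shows that all limit points of $(nT)^{-1}\log\|v_{nT}\|$ lie within $\ve$ of $\lambda_\alpha$. By Borel--Cantelli, $\int_{nT}^{(n+1)T}|F|\ud t=o(n)$, which covers the intermediate times.

Finally, let $q^n\to q$ and choose stationary measures $\fm_n$ for $q^n$. The bound on $\int\mE\ud\fm_n$ is uniform in $n$. Every limit point is stationary for $q$, because solutions depend continuously on the data and the path $W$. Remark~\ref{rem:compact} and Proposition~\ref{prop:FK} give $\lambda_\alpha(q^n)\to\lambda_\alpha(q)$.
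\end{proof}

\begin{remark}\label{rem:cont}
The last paragraph also applies if $\Gamma$ is generated by $(\pm1,\pm1)$, the amplitudes of these four modes are fixed, and all others tend to zero. The limit is then the exponent of the shell case.
\end{remark}

\section{Proof of the main results: the nonlinear equation}\label{sec:nonlin}

Throughout the first two subsections, $\Gamma\subseteq\Gamma_1\subsetneq\Gamma_2$ are lattices, $S=\Gamma_2\setminus\Gamma_1$, and $\mu$ is assumed to be the only invariant measure on $H_{\Gamma_1}$. This is automatic if $\Gamma_1=\Gamma$. Then every measure in the definition of $\lambda_\pm$ has first marginal $\mu$. Under such a measure the components $P_\alpha v$ evolve separately. By Theorem~\ref{thm:linear}, $v$ grows at rate $\max\{\lambda_\alpha:P_\alpha v_0\ne0\}$, and the ergodic theorem gives
\begin{equation}\label{e:pm}
\min_{\alpha\subseteq S}\lambda_\alpha\le\lambda_-\le\lambda_+\le\max_{\alpha\subseteq S}\lambda_\alpha\;.
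\end{equation}
We now apply Lemma~\ref{lem:corr} to the particular solution $v=P_S\omega$ from \eqref{e:exact}.

\subsection{The unstable case}

\begin{proposition}\label{prop:pers}
Suppose that $\lambda_\alpha>0$ for all $\alpha\subseteq S$. If $\omega_0\in H_{\Gamma_2}\setminus H_{\Gamma_1}$ and $\|\omega_0\|_1<\infty$, then $\sup_t\EE|\log\dist(\omega_t,H_{\Gamma_1})|^p<\infty$ for all $p\ge1$.
\end{proposition}

\begin{proof}
We use a last-exit decomposition, as in \cite{PeR}. Fix $r>2p+2$ and $\eta$ with $2r\eta\le\eta_0$. Take $T,\delta$ from Lemma~\ref{lem:corr} with $\ve=\lambda_-/2$, which is positive by \eqref{e:pm}. Set
\[
U_n=AV_{nT}-\log\|v_{nT}\|\;,\qquad L=\max\{U_0,A/\delta-\log\delta\}\;,\qquad b=\lambda_-T/2\;.
\]
On $\{U_n>L\}$ the lemma applies, so the conditional mean of $U_{n+1}-U_n$ is at most $-b$. By \eqref{e:V}, the increments of $U$ and of its martingale part $\mM$ are bounded in $L^r(\PP)$.

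Suppose that $U_n>L+x$ with $x\ge1$, and let $m<n$ be the last index with $U_m\le L$. Then
\[
(U_{m+1}-U_m)+(\mM_n-\mM_{m+1})\ge x+b(n-m-1)\;.
\]
For fixed $m$, Burkholder's inequality bounds the $L^r$ norm of the left-hand side by $C(n-m)^{1/2}$. Summing over $m$,
\[
\PP(U_n>L+x)\le C\sum_{l\ge1}\frac{l^{r/2}}{(x+b(l-1))^r}\le Cx^{1-r/2}\;.
\]
Hence the negative part of $\log\|v_{nT}\|$ is bounded in $L^p(\PP)$. So is $\int_{nT}^{(n+1)T}|F|\ud t$, which covers all times. The positive part is at most $\|\omega_t\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts 2 and 3]
For part 2, take $\Gamma_1=\Gamma$ and $\Gamma_2=\Gamma'$ to obtain \eqref{e:logmom}. Any Krylov--Bogoliubov limit $\mu'$ inherits these bounds by lower semicontinuity.

For part 3, let $\Gamma_2$ be the lattice generated by $\Gamma$ and $\alpha$. If the order is two or three, then $\Gamma_2\setminus\Gamma=\alpha\cup(-\alpha)$, and part 2 applies. If it is four, let $\Gamma_1=\Gamma\cup(\alpha+\alpha)$, so that $S=\alpha\cup(-\alpha)$. Either $H_{\Gamma_1}$ already carries a second invariant measure, or Proposition~\ref{prop:pers} applies and produces one that gives no mass to $H_{\Gamma_1}$.
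\end{proof}

\subsection{The stable case}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
Take $\Gamma_1=\Gamma$, $\Gamma_2=\ZZ^2$ and $4\eta\le\eta_0$, and set $U_n=\log\|v_{nT}\|+AV_{nT}$. By \eqref{e:pm} and Lemma~\ref{lem:corr}, for suitable $T,\delta,b>0$ the drift of $U$ is at most $-b$ on $\{U_n\le\log\delta\}$. If $V_0\le R$, the increments of the martingale part $\mM$ have second moments at most $C_R$. The H\'ajek--R\'enyi inequality gives
\[
\PP\big(\exists n:\mM_n\ge x+bn/2\big)\le C_R\sum_{n\ge1}(x+bn/2)^{-2}\le1/2
\]
for some $x=x(R)$. If $U_0\le\log\delta-x$, then outside this event $U_n\le\log\delta-bn/2$ for all $n$, by induction. Thus $v_{nT}\to0$ with probability at least $1/2$, provided that $V_0\le R$ and $\|v_0\|$ is small in terms of $R$.

Now take any $\omega_0\in H\setminus H_\Gamma$ with $\|\omega_0\|_1<\infty$. Comparing with the path $W=0$, we see that for each $n$, with positive probability,
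\[
\|\omega_{nT}\|\le2e^{-nT}\|\omega_0\|\;,\qquad\int_0^{nT}\|\omega_t\|_1^2\ud t\le\|\omega_0\|^2\;.
\]
On this event \eqref{e:L1} bounds $V_{nT}$ by a constant $R$ independent of $n$. Taking $n$ large and using the Markov property, we conclude that $v_{mT}\to0$ as $m\to\infty$ with positive probability. For a stationary solution, however, $\limsup_m\|v_{mT}\|\ge\|v_0\|$ almost surely, by Poincar\'e recurrence. Every invariant measure is therefore carried by $H_\Gamma$, and equals $\mu$.
\end{proof}

\subsection{A positive exponent}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
The lattice $\Gamma\cup\alpha$ is square. After a rotation and a dilation, which only rescales the viscosity, we may assume that it is $\ZZ^2$ and that $j=(1,1)$. By Remark~\ref{rem:cont} and scaling, it suffices to prove $\lambda_\alpha>0$ in the shell case with $\omega=\sigma Z$ and $\sigma$ large. Here $Z$ is a fixed stationary, non-degenerate Ornstein--Uhlenbeck process on $H_\mZ$. The last assertion of the theorem then follows from Theorems~\ref{thm:linear} and~\ref{thm:main}. The underlying mechanism is the instability of Kolmogorov flow \cite{MS}.

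\emph{An invariant cone.} By \eqref{e:coef}, $\tB(Z,v)=B(Z,\mR v)$, so this term conserves $Q(v)=-\langle\mR v,v\rangle$. Computing the viscous term mode by mode gives
\[
\dot Q=-4Q+2\|\mR v\|_1^2\;.
\]
On $\alpha$ we have $|k|^2=1$ or $|k|^2\ge5$, hence $Q(v)\le\|v\|^2\le\|\mR v\|_1^2$. Start from $v_0=\cos x_1$, for which $Q(v_0)=\|v_0\|^2$. Then $v_t$ stays in the cone of real functions with $Q>0$. With $Y=\|\mR v\|_1^2/Q\ge1$,
\begin{equation}\label{e:Y}
\log\|\Phi_{0,t}\|\ge\int_0^t(Y_s-2)\ud s\;.
\end{equation}

\emph{An increasing quadratic form.} For a quadratic form $G$, let $G'_Z$ be its derivative along $\partial_tv=-\tB(Z,v)$. We construct a form $G$ involving finitely many modes such that $G'_Z(v)\ge c\|v\|^2$ on the cone, for some $c>0$ and all $Z$ near $Z_*=4\cos(x_1+x_2)$.

Set $k^{(n)}=(n+1,n)$, $r_n=1-2/|k^{(n)}|^2$ and $y_n=r_nv_{k^{(n)}}$. Then $r_n=r_{-1-n}$, $r_0=-1$, $r_1=3/5$, and $r_n$ increases for $n\ge0$. For $Z=Z_*$ we have $\dot y_n=r_n(y_{n-1}-y_{n+1})$. Take
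\[
G=\sum_ng_n\Re(y_n\bar y_{n+1})\;,\qquad g_n=\operatorname{sgn}(n+1)\,(1-|n+1|/L)_+\;,
\]
with $\operatorname{sgn}0=0$. Then
\[
G'_{Z_*}=\sum_n(r_{n+1}g_n-r_{n-1}g_{n-1})|y_n|^2+\sum_nr_n(g_n-g_{n-1})\Re(y_{n-1}\bar y_{n+1})\;.
\]
Up to errors $O(1/L)$, the coefficients of the first sum equal $3/5$ for $n=-1,0$, exceed $1$ for $n=-2,1$, and are non-negative otherwise. Up to the same errors, the second sum is $-\Re(y_{-1}\bar y_1+y_{-2}\bar y_0)$. Hence
\[
G'_{Z_*}\ge\big(\tfrac35-\tfrac14\big)\big(|y_{-1}|^2+|y_0|^2\big)-CL^{-1}\|v\|^2\;.
\]
On the cone, $2(|y_{-1}|^2+|y_0|^2)=\sum_{|k|=1}|v_k|^2\ge\frac38\|v\|^2$. This proves the claim at $Z_*$ for large $L$. It extends to a neighbourhood $O$ of $Z_*$, because $G'_Z$ is a bounded form depending linearly on $Z$.

\emph{Averaging.} Let $\Theta=\arctan(G/Q)$. Since $|G|\le C\|v\|^2$ and $1\le\|v\|^2/Q\le Y$, we have $\dot\Theta\ge c\sigma/Y-CY$ whenever $Z\in O$, with a new $c>0$. Fix a non-zero $\chi\in C_c^\infty(O;[0,1])$ and write $\overline Y=t^{-1}\int_0^t\EE Y_s\ud s$, for $t\ge1$. It\^o's formula for the bounded process $\chi(Z)^2\Theta$ gives
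\[
\frac{\sigma}{t}\int_0^t\EE\big[\chi(Z_s)^2/Y_s\big]\ud s\le C\overline Y\;.
\]
By Cauchy--Schwarz the left-hand side is at least $\sigma(\EE\chi(Z_0))^2/\overline Y$. Thus $\overline Y\ge C^{-1}\sqrt\sigma$, and \eqref{e:Y} yields $\lambda_\alpha\ge C^{-1}\sqrt\sigma-2$.
\end{proof}

\section{Projective dynamics and the Furstenberg--Khasminskii formula}\label{sec:proj}

Here we prove Proposition~\ref{prop:FK}. Let $\tH=H_\Gamma$ under Assumption~\ref{a:noise}, and $\tH=H_\mZ$ in the shell case. Fix a stationary measure $\fm$ as in the proposition. Its first marginal is $\mu$, which is carried by $\tH$.

\subsection{The support of a stationary measure}

\begin{lemma}\label{lem:supp}
In the $L^2$ topology, $\supp\fm=\tH\times\mC$ for a set $\mC$ whose complex span is dense in $L_\alpha$.
\end{lemma}

\begin{proof}
Wiener measure has full support, so $\supp\fm$ is preserved by the dynamics driven by any continuous path $W$ starting at zero. In particular, smooth pairs are dense in it.

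\emph{Product structure.} We adapt the saturation argument of \cite{AS}. Let $\mT$ be the vector space of trigonometric polynomials $g\in\tH$ such that $\supp\fm$ is invariant under $(\omega,\pi)\mapsto(\omega+ag,\pi)$ for all $a\in\RR$. It suffices to check this invariance on smooth pairs. The path $W_s=sg/t$ moves such a pair to $(\omega+g,\pi)+o(1)$ at time $t\downarrow0$. So $H_\mZ\subseteq\mT$.

Next let $g\in\mT$, and start from $(\omega+t^{-1/2}g,\pi)$ with $W=0$. Then $y_s=\omega_{ts}-t^{-1/2}g$ and $w_s=v_{ts}$ solve
\begin{align*}
\partial_sy&=-B(g,g)+t^{1/2}\big(\Delta g-\tB(g,y)\big)+t\big(\Delta y-B(y,y)\big)\;,\\
\partial_sw&=-t^{1/2}\tB(g,w)+t\big(\Delta w-\tB(y,w)\big)\;.
\end{align*}
For small $t$, the $H^3$ energy estimate bounds $y$ and $w$ on $[0,1]$ uniformly in $t$. Hence $(y_1,w_1)\to(\omega-B(g,g),\pi)$ in $L^2$, and this point lies in $\supp\fm$.

Suppose $g_1,g_2\in\mT$ each involve a single pair of frequencies. For $g=a(g_1\pm g_2)$ we have $B(g,g)=\pm a^2\tB(g_1,g_2)$, so $\tB(g_1,g_2)\in\mT$. Therefore the set of $k$ for which $e_k$ lies in the complexification of $\mT$ contains $\mZ$, and contains $j+k$ whenever it contains $j,k$ with $c(j,k)\ne0$. Under Assumption~\ref{a:noise}, such a set contains $\Gamma\setminus\{0\}$, by \cite[Proposition 4.4]{HM}. In both cases $\mT$ is dense in $\tH$, so $\supp\fm=\tH\times\mC$.

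\emph{Irreducibility.} Let $X\neq\{0\}$ be the closed complex span of $\mC$. It is invariant under $\Phi_{0,t}$ for $W=0$ and any $\omega_0\in\tH$. Taking $\omega_0=0$, it is invariant under the heat semigroup, and hence under the projection onto each circle $\{|k|=R\}$. Differentiating $\Phi_{0,t}v$ at $t=0$ then shows that $\tB(e_j,\cdot)$ preserves the trigonometric polynomials in $X$, for every frequency $j$ of $\tH$.

Take a non-zero polynomial $v\in X$ with the fewest modes. These lie on one circle. Suppose that two of them are $k\ne k'$. Choose a frequency $j$ of $\tH$ with $c(j,k)\ne0$ and $j\cdot(k-k')\ne0$. Under Assumption~\ref{a:noise} this only excludes two lines and a circle. In the shell case it is possible because $c(j,k)\ne0$ for all $j\in\mZ$ and $k\in\alpha$. The projection of $\tB(e_j,v)$ onto the circle through $k+j$ is non-zero and omits $k'+j$, which contradicts minimality. So $X$ contains some $e_k$.

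If $e_k\in X$ and $c(j,k)\ne0$, then $e_{k+j}\in X$. In the shell case this gives $X=L_\alpha$. Otherwise, any non-zero $k'\in\alpha$ is reached in two steps, through a point $l\in\alpha$ with $c(l-k,k)\,c(k'-l,l)\ne0$. Such a point exists, since only finitely many lines and circles are excluded.
\end{proof}

\subsection{Coupling of the linear flows}

Write $J_n=\Phi_{n,n+1}$, and $J_n'$ for the same operator along a second solution $\omega'$.

\begin{lemma}\label{lem:couple}
There is a $\gamma>0$ such that, as $\omega_0'\to\omega_0$ in $\tH$, the two solutions can be coupled so that $\sup_{n\ge0}e^{\gamma n/8}\|J_n-J'_n\|\to0$ in probability.
\end{lemma}

\begin{proof}
Let $d_n^2=\int_0^ne^{\gamma t}\|\omega_t-\omega_t'\|^2\ud t$. We first find couplings with $d_\infty\to0$ in probability. In the shell case it suffices to use the same noise.

Under Assumption~\ref{a:noise} we use \cite[Propositions 4.13 and 4.14]{HM}, extended to non-integer times as in \cite[Lemma 3.3]{NPX}. These give a $\gamma>0$ with the following property. For $\omega_0,\xi\in\tH$ with $\|\xi\|=1$, there is an $\RR^{\mZ}$-valued process $h$ such that
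\[
\EE\|D_\xi\omega_t-\mathcal D^h\omega_t\|^2\le Ce^{-2\gamma t}\;,\qquad\sup_n\EE\Big|\int_0^nh\cdot\ud\beta\Big|\le C\;.
\]
Here $D_\xi$ is the derivative in the initial condition, $\mathcal D^h$ is the Malliavin derivative in the direction $h$, and the integral is in the sense of Skorokhod. The constant is uniform over bounded sets of $\omega_0$.

Let $f$ be a smooth cylindrical function on $L^2([0,n],e^{\gamma t}\ud t;\tH)$, bounded by one and $1$-Lipschitz. Integration by parts gives
\[
D_\xi\EE f(\omega)=\EE\Big[f(\omega)\int_0^nh\cdot\ud\beta\Big]+\EE\big[Df(\omega)(D_\xi\omega-\mathcal D^h\omega)\big]\;,
\]
which is bounded uniformly in $n$ and $f$. By approximation and Kantorovich duality, there is a coupling with $\EE[1\wedge d_n]\le C\|\omega_0-\omega_0'\|$. Couplings of two fixed laws on $C([0,\infty);\tH)$ form a compact set, and $d_n$ is continuous and increasing in $n$. So the same holds for $n=\infty$.

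To pass to $J_n$, use $\|\tB(f,g)\|_{-1}^2\le C\|f\|^2\|g\|\|g\|_1$ and the second bound in \eqref{e:F}. The energy estimate for the difference of two solutions of \eqref{e:lin} gives
\[
\|J_n-J_n'\|^2\le K_n\Big(\int_n^{n+1}\|\omega_t-\omega_t'\|^2\ud t\Big)^{1/2}\le K_ne^{-\gamma n/2}d_\infty\;,
\]
where
\[
K_n=C\sup_{[n,n+1]}(\|\omega\|+\|\omega'\|)\exp\Big(C\int_n^{n+1}\big(\|\omega\|_1^{4/3}+\|\omega'\|_1^{4/3}\big)\ud t\Big)\;.
\]
By \eqref{e:exp} and the usual enstrophy estimate, $\EE K_n$ is bounded uniformly in $n$ and over bounded initial data. So $\sup_ne^{-\gamma n/4}K_n$ has bounded mean, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:FK}]
We may assume that $\fm$ is ergodic. Set $\ell=\int F\ud\fm$. For $\fm$-almost every initial condition, $v_t$ grows at rate $\ell$ almost surely. Hence $-\infty<\ell\le\lambda_\alpha$. Suppose that $\ell<\lambda_\alpha$.

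Along a two-sided stationary solution $\omega$, the operators $J_n$ are compact and injective, and $\EE\log^+\|J_0\|<\infty$. We use the multiplicative ergodic theorem \cite{LL} in its usual formulation through Lyapunov norms. Almost surely there are equivariant splittings $L_\alpha=E^u_n\oplus E^s_n$ with $E^u_n\ne\{0\}$, where $E^s_0$ is the closed subspace of vectors with growth rate less than $\lambda_\alpha$. There are also numbers $\ell<b<a<\lambda_\alpha$ and norms $[\,\cdot\,]_n$ such that, for $u\in E_n^u$ and $w\in E_n^s$,
\[
[u+w]_n=\max\{[u]_n,[w]_n\}\;,\qquad[J_nu]_{n+1}\ge e^a[u]_n\;,\qquad[J_nw]_{n+1}\le e^b[w]_n\;.
\]
Finally, $\frac12\|\cdot\|\le[\,\cdot\,]_n\le K_\ve e^{\ve n}\|\cdot\|$ for all $n\ge0$ and $\ve>0$, with a finite random $K_\ve$.

Fix such a realisation and a vector $\pi\notin E^s_0$. We claim that there is a $\delta>0$ such that
\begin{equation}\label{e:pert}
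\|\pi-\pi'\|+\sup_{n\ge0}e^{\gamma n/8}\|J_n-J_n'\|\le\delta\quad\Longrightarrow\quad\liminf_{n\to\infty}\frac1n\log\|J'_{n-1}\cdots J'_0\pi'\|>\ell\;.
\end{equation}
Take $\ve<\min\{\gamma/8,b-\ell\}$. In the Lyapunov norms, $J_n'-J_n$ has size at most $2K_\ve e^\ve\delta$, which we make smaller than $(e^a-e^b)/2$. Then $J_n'$ preserves the cones $\{[w]_n\le[u]_n\}$ and expands them by at least $e^b$. The unperturbed orbit of $\pi$ enters the interior of these cones after finitely many steps, so for small $\delta$ the perturbed orbit does too. Its growth rate is then at least $b-\ve$, which proves \eqref{e:pert}.

By Lemma~\ref{lem:supp}, a countable subset of $\mC$ has dense span. Since $E_0^s$ is a proper closed complex subspace, some $\pi\in\mC$ satisfies $\PP(\pi\notin E^s_0)>0$. Fix a past $(\omega_t)_{t\le0}$ for which the conditional probability of this event is positive and the conclusions above hold almost surely. The future is then a solution started from $\omega_0$.

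By Lemma~\ref{lem:supp} again, $(\omega_0,\pi)\in\supp\fm$. It is therefore a limit of initial conditions $(\omega_0',\pi')$ whose growth rate is almost surely $\ell$. By Lemma~\ref{lem:couple}, once they are close enough, the hypothesis of \eqref{e:pert} and the event $\pi\notin E^s_0$ hold together with positive probability. This is a contradiction.
\end{proof}

\section{Lower bounds for the stochastic flow}\label{sec:lower}

It remains to prove Proposition~\ref{prop:drop}. Of the earlier results, this section uses only Lemma~\ref{lem:apriori}. We shall bound $\|v_t\|$ from below over a short time, and deduce that the frequency falls by a fixed factor.

\begin{proposition}\label{prop:step}
For every $\vr\in(0,1/3]$ there is a $c>0$ with the following property. Set $N=\Lambda_0^{1/2}$ and $t_N=N^{-3}+N^{-1/2}$. For every $K$,
\[
\PP\big(\Lambda_{t_N}>(1-c)\Lambda_0\big)\to0\qquad\text{as }N\to\infty\;,
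\]
uniformly over initial data with $|\omega_0|_{3\vr}\le K$, and locally uniformly in $q$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:drop}]
We use the analytic smoothing of \cite{FT}, applied to $\omega-W$: bounds on $\|\omega_0\|$ and $\sup_{[0,1]}\|W\|$ imply a bound on $\sup_{[1/2,1]}|\omega|_{3\vr}$, for some $\vr>0$ depending on them. Together with \eqref{e:L1}, this gives $\vr$ and $K$, depending on $R$ and $\ve$, such that the event
\[
\mathcal A=\Big\{\sup_{[1/2,1]}|\omega|_{3\vr}\le K\;,\quad\Lambda_t\le K\Lambda_s\ \text{ for }0\le s\le t\le1\Big\}
\]
has probability at least $1-\ve/2$. Choose $m$ with $K^2(1-c)^m\le\ve$. Define stopping times by $s_0=1/2$ and $s_{i+1}=s_i+t_{N_i}$, where $N_i^2=\Lambda_{s_i}$.

On $\mathcal A\cap\{\Lambda_1>\ve\Lambda_0\}$ we have $\Lambda_t\ge\ve L/K$ throughout $[0,1]$, so $s_m\le1$ for large $L$. By the choice of $m$, on this event $\Lambda_{s_{i+1}}>(1-c)\Lambda_{s_i}$ for some $i<m$. By Proposition~\ref{prop:step} and the strong Markov property, the event has probability at most $\ve/2$ for large $L$.
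\end{proof}

We shall use three estimates for complex-valued functions:
\begin{align}
|\tB(f,g)|_r&\le C_\vr|f|_{2\vr}|\nabla g|_r\;,&&|r|\le\vr\;,\label{e:B1}\\
|B(f,f)|_r&\le C|f|_r^{1/2}|\nabla f|_r^{3/2}\;,&&r\ge0\;,\label{e:B2}\\
|\langle\tB(g,f),f\rangle_r|&\le C_0\|g\|\,\big||\nabla|^{1/2}f\big|_r^2\;,&&|r|\le1\;,\ g\in H_\mZ\;.\label{e:B3}
\end{align}
They follow from $e^{r|k+l|}\le e^{|r||l|}e^{r|k|}$ and Young's inequality for convolutions. For \eqref{e:B1} and \eqref{e:B3} use $|c(l,k)|\le2|l||k|$. For \eqref{e:B2} use $\sum_k|f_k|/|k|\le C\|f\|_{1/2}$.

\subsection{Shearing towards low frequencies}

Call $g\in C_c^\infty((0,1);H)$ \emph{admissible} if $2C_0\int_0^1\|g_s\|\ud s\le\vr$ and each $g_s$ lies in $H_{\{\pm j\}}$ or in $H_{\{\pm j'\}}$. In particular $B(g_s,g_s)=0$. Let $\theta_g$ be the time-one flow of the velocity field $\mK g_s$.

\begin{lemma}\label{lem:shear}
There is a $c=c(\vr)\in(0,1/4)$ with the following property. Let $\Pi_N$ be the projection onto $\{|k|^2\le(1-4c)N^2\}$. If $\|v^n\|=1$ and $\|v^n\|_1=N_n\to\infty$, then along a subsequence, for some admissible $g$,
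\[
\liminf_n\|\Pi_{N_n}(v^n\circ\theta_g^{-1})\|>0\;.
\]
\end{lemma}

\begin{proof}
Fix $x\in\TT^2$ and $\xi\in\RR^2$ with $|\xi|\le1$, and write $\xi_g=D\theta_g(x)^{-\top}\xi$. We claim that $|\xi_g|<1$ for some admissible $g$. We may assume $|\xi|=1$. The shear with vorticity $\cos(j\cdot(\,\cdot-x))$, run for a small time $a$ of either sign, fixes $x$ and acts by
\[
\xi\mapsto\xi-a|j|^{-2}(\xi\cdot j^\perp)\,j\;.
\]
For one sign of $a$ this shortens $\xi$, unless $(\xi\cdot j)(\xi\cdot j^\perp)=0$. The same holds for $j'$. If both fail, one of $j,j'$ is parallel to $\xi$ and the other is orthogonal to it. In coordinates where $\xi=(1,0)$, two successive shears then give $(1,0)\mapsto(1,a)\mapsto(1-a^2,a)$, of squared length $1-a^2+a^4<1$. This proves the claim. By compactness there is a $c>0$ such that every such $(x,\xi)$ has $|\xi_g|^2<1-4c$ for some admissible $g$.

Pass to a subsequence along which $v^n$ has a semiclassical measure $\varpi$ on $\TT^2\times\RR^2$ at scale $1/N_n$, see \cite[Chapter 5]{Zwo}. The normalisation implies that $\varpi$ is a probability measure with $\int|\xi|^2\ud\varpi\le1$. So its support contains a point with $|\xi|\le1$. Choose $g$ for that point. By the change of variables formula for symbols \cite[Chapter 9]{Zwo}, the measure of $v^n\circ\theta_g^{-1}$ is the image of $\varpi$ under $(x,\xi)\mapsto(\theta_g(x),\xi_g)$. It gives positive mass to the open set $\{|\xi|^2<1-4c\}$, which implies the result.
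\end{proof}

\subsection{A holomorphic adjoint solution}

The heat operator has no spectral gaps large enough to absorb a first-order perturbation. The next lemma replaces them by a frequency threshold that moves in time. We write $(f,g)=\int fg$ for the bilinear pairing, and $\mB^\top$ for the corresponding transpose.

\begin{lemma}\label{lem:adj}
Let $T=N^{-1/2}$. Let $(\mB_s)_{s\in[0,T]}$ be a continuous family of operators $H^1\to L^2$ with $|\mB_sf|_r\le K|\nabla f|_r$ for $r\in\{0,-\vr\}$. Let $\psi^0=\Pi_N\psi^0$ with $\|\psi^0\|\le1$. If $N$ is large in terms of $K$ and $c$, there is a $\psi$ with
\[
\|\psi-\psi^0\|\le N^{-1/2}\;,\qquad|\psi|_\vr\le2e^{\vr N}\;,
\]
such that every $L^2$ solution of $\partial_sv=\Delta v-\mB_sv$ satisfies
\begin{equation}\label{e:obs}
|(\psi,v_0)|\le2e^{(1-2c)N^2T}\|v_T\|\;.
\end{equation}
If $\mB$ depends holomorphically on a parameter, with the same $K$, then so does $\psi$.
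\end{lemma}

\begin{proof}
Let $\kappa=cN^2/T=cN^{5/2}$, and set
\[
\varphi(s)=(1-3c)N^2s+\kappa s^2/2\;,\qquad p_k(s)=|k|^2-\varphi'(s)\;.
\]
We look for a solution $\Psi=e^\varphi\chi$ of the adjoint equation $\partial_s\Psi=-\Delta\Psi+\mB^\top\Psi$, that is,
\[
\partial_s\chi_k=p_k\chi_k+(\mB^\top\chi)_k\;.
\]
Each $p_k$ decreases with slope $-\kappa$. Let $s_k$ be the point of $[0,T]$ closest to its zero, and define
\[
(\mathcal Gf)_k(s)=|k|\int_{s_k}^s\exp\Big(\int_{s'}^sp_k\Big)f_k(s')\ud s'\;.
\]
For $s'$ between $s_k$ and $s$, the exponential is at most $e^{-\kappa(s-s')^2/2}$. If $|k|\ge2N$, then $s_k=T$ and it is also at most $e^{-|k|^2|s-s'|/2}$. So, uniformly in $k$, the kernel of $\mathcal G$ is dominated by a convolution kernel whose $L^1$ norm is at most $CN\kappa^{-1/2}$ and whose $L^2$ norm is at most $CN\kappa^{-1/4}$. For functions with values in any of the spaces with norm $|\cdot|_r$, this gives
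\[
\|\mathcal G\|_{L^2_s\to L^2_s}\le CN^{-1/4}\;,\qquad\|\mathcal G\|_{L^2_s\to C_s}\le CN^{3/8}\;.
\]

Put $\chi^0_k(s)=\exp(\int_0^sp_k)\psi^0_k$. Since $p_k\le-cN^2$ on the frequencies of $\psi^0$, we have $|\chi^0(s)|_r\le e^{-cN^2s}|\psi^0|_r$. By duality, $|\nabla|^{-1}\mB_s^\top$ has norm at most $K$ for $|\cdot|_r$, when $r\in\{0,\vr\}$. Thus, for large $N$, the equation
\[
\chi=\chi^0+\mathcal G|\nabla|^{-1}\mB^\top\chi
\]
is solved by a Neumann series, which converges in $L^2_s$ for both values of $r$. Its sum has $L^2_s$ norm at most $CN^{-1}|\psi^0|_r$. Therefore
\[
\sup_{s\le T}|\chi(s)-\chi^0(s)|_r\le CN^{-5/8}|\psi^0|_r\;,\qquad r\in\{0,\vr\}\;.
\]
Set $\psi=\chi(0)$. The two bounds on $\psi$ follow, and holomorphy follows from the uniform convergence of the series. Finally, $\Psi$ is smooth in space and $(\Psi_s,v_s)$ is constant. As $\|\Psi_T\|\le2e^{\varphi(T)}$ and $\varphi(T)\le(1-2c)N^2T$, we obtain \eqref{e:obs}.
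\end{proof}

We also need a standard estimate of Cartan type.

\begin{lemma}\label{lem:cartan}
Let $f$ be holomorphic on $\{|z|<2\}$, with $|f|\le1$ and $f(1)\ne0$. Let $\fz$ be a centred real Gaussian variable with standard deviation $a\in(0,1/2]$. Then, for a universal $C$,
\[
\EE\big[-\log|f(\fz)|\,1_{\{|\fz|\le1/2\}}\big]\le C\log(1/a)\,\big(-\log|f(1)|\big)\;.
\]
\end{lemma}

\begin{proof}
By the Blaschke factorisation, $-\log|f|$ is the sum of a non-negative harmonic function and of the Green functions $G(\cdot,z_i)$ of the disc, over the zeros $z_i$ of $f$. It suffices to treat each term. Harnack's inequality handles the harmonic function and the zeros with $|z_i|\ge3/2$. If $|z_i|<3/2$, then $G(1,z_i)$ is bounded below by a positive constant. On $\{|\fz|\le1/2\}$ we also have $G(\fz,z_i)\le\log(4/|\fz-\Re z_i|)$. The expectation of this over the event is at most $C\log(1/a)$, because $\fz$ has density at most $1/a$.
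\end{proof}

\subsection{The drop in frequency}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Take $c$ from Lemma~\ref{lem:shear}. Consider any sequence of data and amplitudes as in the statement, with $\|v_0\|=1$ and $N\to\infty$. It suffices to prove the claim along a subsequence, and we omit the index.

If a subsequence of $v_0$ has a non-zero weak limit, take $g=0$. Otherwise $\|v_0\|_{-1}\to0$, and we take $g$ from Lemma~\ref{lem:shear}. In both cases, along a subsequence,
\begin{equation}\label{e:mass}
\|\Pi_N(v_0\circ\theta_g^{-1})\|^2\ge2m_0
\end{equation}
for some $m_0>0$. Constants below may depend on $g,m_0,K,\vr$, but not on $N$.

Put $\tau=N^{-3}$ and $h_s=\tau^{-1}g_{s/\tau}$, extended by zero for $s\ge\tau$. If $g\ne0$, the Cameron--Martin norm of $h$ is of order $N^{9/2}$. We can then write
\[
W=W'+\fz h\;,
\]
where $\fz$ is a centred Gaussian with standard deviation of order $N^{-9/2}$, independent of $W'$. If $g=0$, put $W'=W$ and $\fz=0$. With probability tending to one, $\|W'\|$ and $\|\fz h\|$ are at most one on $[0,t_N]$. We fix a path $W'$ with this bound. For complex $|z|<2$, let $(\omega^z,v^z)$ be the solution driven by $W'+zh$.

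\emph{Step 1: bounds for complex $z$.} Since $B(h,h)=0$, the function $y=\omega^z-W'-zh$ solves
\[
\partial_sy=\Delta(y+W'+zh)-B(y+W',y+W')-z\tB(h,y+W')\;.
\]
Let $a(s)=2C_0\int_0^s\|h\|$, which lies in $[0,\vr]$, and measure $y$ with the radius $r=3\vr-a(s)$. The decrease of the radius contributes $-2C_0\|h\|\,||\nabla|^{1/2}y|_r^2$ to $\frac12\frac{\ud}{\ud s}|y|_r^2$. By \eqref{e:B3}, this absorbs the term $z\tB(h,y)$. The viscosity and \eqref{e:B2} control the quadratic term, so
\[
\frac{\ud}{\ud s}|y|_r^2\le C(1+|y|_r^6)+C\|h\|(1+|y|_r^2)\;.
\]
As $\int\|h\|$ is bounded and $t_N\to0$, for large $N$ the solution exists on $[0,t_N]$ and
\begin{equation}\label{e:ybd}
\sup_{s\le t_N}|\omega_s^z-zh_s|_{2\vr}\le C\;.
\end{equation}
For $v^z$ we use the negative radius $r=-a(s)$. Since $Mh=h$, the term containing $zh$ is absorbed in the same way. By \eqref{e:B1} and \eqref{e:ybd}, the viscosity controls the rest, and $\frac{\ud}{\ud s}|v^z|_r^2\le C|v^z|_r^2$. Hence, for large $N$,
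\begin{equation}\label{e:vbd}
|v^z_\tau|_{-\vr}\le2\;.
\end{equation}
These estimates hold for the Galerkin approximations, which are holomorphic in $z$. For fixed $N$, the approximations of $v^z$ are also bounded in $L^2$ uniformly in $z$. By Vitali's theorem, $z\mapsto\omega^z$ is holomorphic with values in $C([0,t_N];H^3)$, and $z\mapsto v^z_\tau$ with values in $L^2$.

\emph{Step 2: the value $z=1$.} Let $w$ solve $\partial_sw=-B(h,w)$ with $w_0=v_0$, so that $w_\tau=v_0\circ\theta_g^{-1}$. The flow maps preserve area and have bounded derivatives. So $\|w_s\|_1\le CN$ and $\|w_s\|_{-1}\le C\|v_0\|_{-1}$. The operator $B(h,\cdot)$ is skew-adjoint and preserves $L_S$. Using \eqref{e:ybd}, the energy estimate for $d=v^1-w$ reads
\[
\frac{\ud}{\ud s}\|d\|^2\le C(1+\|h\|)\|d\|^2+CN^2+C\|h\|\|v_0\|_{-1}^2\;.
\]
Here the term $CN^2$ accounts for $\Delta w$ and $\tB(M(\omega^1-h),w)$, and the last term for $B(w,h)$. Now $N^2\tau\to0$, and either $h=0$ or $\|v_0\|_{-1}\to0$. Therefore
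\begin{equation}\label{e:close}
\|v^1_\tau-v_0\circ\theta_g^{-1}\|\to0\;,
\end{equation}
uniformly in $W'$.

\emph{Step 3: from $z=1$ to $z=\fz$.} Apply Lemma~\ref{lem:adj} to $\mB_s^z=P_S\tB(M\omega^z_{\tau+s},\cdot)$, with $\psi^0$ the complex conjugate of $\Pi_N(v_0\circ\theta_g^{-1})$. The hypotheses hold by \eqref{e:B1} and \eqref{e:ybd}, because $h$ vanishes after time $\tau$. We obtain a holomorphic function
\[
f(z)=(\psi^z,v^z_\tau)\;,\qquad|z|<2\;.
\]
By \eqref{e:vbd}, $|f|\le4e^{\vr N}$. By \eqref{e:mass} and \eqref{e:close}, $|f(1)|\ge m_0$ for large $N$. If $g\neq0$, apply Lemma~\ref{lem:cartan} to $f/(4e^{\vr N})$. Markov's inequality gives
\[
\PP\big(|\fz|\le1/2\,,\ |f(\fz)|<e^{-N^{5/4}}\,\big|\,W'\big)\le CN^{-1/4}\log N\;.
\]
If $g=0$, then $f$ is constant and this bound is trivial. The pair $(\omega^\fz,v^\fz)$ is the actual solution. So \eqref{e:obs} shows that, with probability tending to one,
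\begin{equation}\label{e:lower}
\|v_{t_N}\|\ge\tfrac12\exp\big(-N^{5/4}-(1-2c)N^{3/2}\big)\;.
\end{equation}

\emph{Step 4: conclusion.} By \eqref{e:ybd} and the bound on $\fz h$, with probability tending to one $\omega$ is bounded in $C^1(\TT^2)$ on $[0,t_N]$ by a constant. Then $F\le-\Lambda+C$, and \eqref{e:lower} gives
\[
\int_0^{t_N}\Lambda_s\ud s\le(1-2c+o(1))N^{3/2}\;.
\]
By \eqref{e:L1}, $\Lambda_{t_N}\le e^{Ct_N}\Lambda_s$ for all $s\le t_N$. Since $t_N\ge N^{-1/2}$, we conclude that $\Lambda_{t_N}\le(1-2c+o(1))N^2$, which is at most $(1-c)\Lambda_0$ for large $N$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AN} S.~Agmon and L.~Nirenberg. Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space. \emph{Comm. Pure Appl. Math.} 20 (1967).
\bibitem{AS} A.~Agrachev and A.~Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. \emph{J. Math. Fluid Mech.} 7 (2005).
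\bibitem{BBPS} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith. Non-uniqueness of stationary measures for stochastic systems with almost surely invariant manifolds. arXiv:2505.22903.
\bibitem{Ben} M.~Bena\"im. Stochastic persistence. Preprint, 2018.
\bibitem{BR} A.~Blessing (Neam\c tu) and T.~Rosati. Quantitative instability for stochastic scalar reaction-diffusion equations. arXiv:2406.04651.
\bibitem{CZH} M.~Coti Zelati and M.~Hairer. A noise-induced transition in the Lorenz system. \emph{Comm. Math. Phys.} 383 (2021).
\bibitem{FT} C.~Foias and R.~Temam. Gevrey class regularity for the solutions of the Navier--Stokes equations. \emph{J. Funct. Anal.} 87 (1989).
\bibitem{FS} J.~F\"oldes and D.~Stacy. Stochastic persistence in infinite dimensions. arXiv:2601.19145.
\bibitem{FK} H.~Furstenberg and Y.~Kifer. Random matrix products and measures on projective spaces. \emph{Israel J. Math.} 46 (1983).
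\bibitem{HM} M.~Hairer and J.~C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164 (2006).
\bibitem{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati and J.~Yi. Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations. arXiv:2411.10419.
\bibitem{HR} M.~Hairer and T.~Rosati. Spectral gap for projective processes of linear SPDEs. Preprint, 2023.
\bibitem{HS} M.~Hairer and D.~Stacy. Asymptotics of Lyapunov exponents and phase transitions for fluids with degenerate forcing. arXiv:2607.05097.
\bibitem{LLL} Z.~Lian, R.~Liu and K.~Lu. Unique ergodicity for the projective process of the 2D Navier--Stokes equation with nondegenerate noise. arXiv:2608.18075.
\bibitem{LL} Z.~Lian and K.~Lu. Lyapunov exponents and invariant manifolds for random dynamical systems in a Banach space. \emph{Mem. Amer. Math. Soc.} 206 (2010).
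\bibitem{Mar} C.~Marchioro. An example of absence of turbulence for any Reynolds number. \emph{Comm. Math. Phys.} 105 (1986).
\bibitem{Mat} J.~C. Mattingly. Ergodicity of 2D Navier--Stokes equations with random forcing and large viscosity. \emph{Comm. Math. Phys.} 206 (1999).
\bibitem{MS} L.~D. Meshalkin and Ya.~G. Sinai. Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid. \emph{J. Appl. Math. Mech.} 25 (1961).
\bibitem{NPX} V.~Nersesyan, X.~Peng and L.~Xu. Large deviations principle via Malliavin calculus for the Navier--Stokes system driven by a degenerate white-in-time noise. arXiv:2201.12977.
\bibitem{PeR} R.~Pemantle and J.~S. Rosenthal. Moment conditions for a sequence with negative drift to be uniformly bounded in $L^r$. \emph{Stochastic Process. Appl.} 82 (1999).
\bibitem{PR} S.~Punshon-Smith and T.~Rosati. Unique ergodicity of projective cocycles over the 2D stochastic Navier--Stokes equations. arXiv:2609.01697.
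\bibitem{Row} K.~Rowan. Superexponential dissipation enhancement on $\mathbb T^d$. arXiv:2509.02081.
\bibitem{Rue} D.~Ruelle. Characteristic exponents and invariant manifolds in Hilbert space. \emph{Ann. of Math.} 115 (1982).
\bibitem{Sta} D.~Stacy. Lyapunov exponents for passive scalars in white-in-time flows. arXiv:2609.26588.
\bibitem{Zwo} M.~Zworski. \emph{Semiclassical Analysis}. Graduate Studies in Mathematics 138, American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
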